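\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dc}[1]{\|#1\|_{\mathrm{DC}}}

\title{Multiserver Convex Chasing Is Competitive with Extra Servers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bubeck, Rabani and Sellke proved that convex bodies cannot be chased competitively once there are at least two servers and two dimensions. We show that a bounded number of extra online servers removes this obstruction, with no restriction on the convex requests. For all $h$ and $d$, a deterministic algorithm with $(2^dh)^{O(d^2)}$ servers chases convex functions in $\RR^d$ with competitive ratio $(2^dh)^{O(d^2)}$ against $h$ offline servers. In fixed dimension, both quantities are polynomial in $h$. The main tool is a weak $\eps$-net for convex sets whose points are Lipschitz functions of the underlying measure, in a metric much weaker than the Wasserstein distance.

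We also show that polynomial dependence on both parameters is impossible. A deterministic algorithm needs $2^{\Omega(\min\{h,\sqrt d\})}$ servers to have any finite competitive ratio, and its ratio is $2^{\Omega(\min\{h,\sqrt d\})}$ however many servers it has. Already against two offline servers, more than $d/2$ online servers are necessary.
\end{abstract}

\section{Introduction}

\paragraph{Motivation and problem statement.}
In convex body chasing~\cite{FL93}, one server in $\RR^d$ must move into each of a sequence of convex sets, revealed one at a time, and pays the distance it travels. In the $k$-server problem~\cite{MMS90}, the requests are points and any one of $k$ servers may serve them. Both problems are now well understood. Convex bodies and functions can be chased with competitive ratio $O(d)$~\cite{BLLS19,AGGT21,Sel20}, which is optimal in every norm~\cite{Chr26}. The deterministic $k$-server ratio is $k$~\cite{CKZ26}, and the worst-case randomized ratio is $\Theta(\log^2k)$~\cite{BCR23,OAI26}.

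Bubeck, Rabani and Sellke~\cite{BRS21} introduced the common generalization. Here $k$ servers face a sequence of convex functions, and in each step they pay for their movement and for the smallest value of the function at a server. This is the natural model for maintaining several solutions to a changing convex problem, as in online clustering. Those authors gave an $O(k)$-competitive algorithm on the line. They then proved that for $k,d\ge2$ no algorithm has a finite ratio, even with randomization and even for convex bodies. The positive results that we know in higher dimensions restrict the requests, to well-sharpened functions~\cite{BRS21} or to clustering objectives~\cite{CHM26}.

We ask whether the general problem can be solved after all. Following the resource augmentation paradigm of Sleator and Tarjan~\cite{ST85}, we compare $k$ online servers with $h<k$ offline servers. Let $\kappa(h,d)$ be the least $k$ for which some deterministic algorithm has a finite competitive ratio. The results above give $\kappa(1,d)=1$ and $\kappa(h,1)\le h$, and $\kappa(h,d)>h$ in all other cases. To our knowledge, it was not known whether even $\kappa(2,2)$ is finite. Extra servers do not help by themselves. On the line, no number of servers can compete with one against an adversary who keeps requesting the complement of a tiny neighborhood of the online servers. So convexity has to be used, although the set of configurations that serve a request is not convex.

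\paragraph{Our results.}
We prove that $\kappa(h,d)$ is always finite. A deterministic algorithm with $(2^dh)^{O(d^2)}$ servers has movement cost at most $(2^dh)^{O(d^2)}$ times the optimum, and service cost at most twice the optimum (Theorem~\ref{thm:main}). The bounds do not depend on the number of requests, their diameter, or any Lipschitz or curvature parameter. The algorithm also handles non-convex requests made of boundedly many convex pieces. We make no claim of computational efficiency.

The proof finds a fractional solution and rounds it with a weak $\eps$-net, which is the pattern of Alon and Kleitman's proof of the $(p,q)$-theorem~\cite{AK92}. The difficulty is that both steps must be stable over time. Our fractional solution is the law of a randomly perturbed minimizer of a truncated work function. The Steiner point algorithms of~\cite{BKLLS20,AGGT21,Sel20} use the fact that the \emph{mean} of such a law moves slowly. We show that the integral of every \emph{convex} Lipschitz function moves slowly. We then construct weak $\eps$-nets that are Lipschitz with respect to this weak notion of closeness (Theorem~\ref{thm:net}). Weak $\eps$-nets for convex sets are due to Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK92}. Rok and Smorodinsky~\cite{RS15} constructed them for points moving along algebraic trajectories, but a bound on the distance traveled by the net is a different requirement.

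In the other direction, we show that $\kappa(2,d)>d/2$, that $\kappa(h,d)\ge d^{\Omega(h)}$ for $h\ge2$ and $d\ge h^3$, and that $\kappa(h,d)\ge2^{\Omega(\min\{h,\sqrt d\})}$ (Theorem~\ref{thm:servers}). The last bound also holds for the deterministic competitive ratio, whatever the number of servers (Theorem~\ref{thm:ratio}). Thus for $h=d$, the number of servers needed and the best achievable ratio are both $\exp(d^{\Theta(1)})$. We leave open the right exponent of $h$ in fixed dimension, whether $\kappa(2,d)$ is polynomial in $d$, and how much randomization helps against an oblivious adversary.

\section{Chasing Convex Functions with Extra Servers}

A request is a function $f:\RR^d\to[0,+\infty]$ that is not identically $+\infty$. We say that it \emph{has $m$ pieces} if every sublevel set $\{f\le s\}$ with $s<\infty$ is a union of at most $m$ closed convex sets. Lower semicontinuous convex functions have one piece, and a minimum of $m$ such functions has $m$ pieces. A convex body is identified with the function that is $0$ on it and $+\infty$ elsewhere.

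All servers start at the origin; other starting points only add a constant to the bounds. After seeing $f_t$, the algorithm moves its servers to $x_{t,1},\dots,x_{t,k}$. It pays the Euclidean movement cost $\sum_j|x_{t,j}-x_{t-1,j}|$ and the service cost $\min_jf_t(x_{t,j})$. Let $\OPT_h$ be the optimal offline total cost with $h$ servers. An algorithm is $c$-competitive if its total cost $\ALG$ is at most $c\cdot\OPT_h$ plus a constant independent of the requests.

\begin{thm}\label{thm:main}
For all $h,d,m\ge1$ there are $k,C\le(2^dhm)^{O(d^2)}$ and a deterministic online algorithm with $k$ servers that, on every sequence of requests with $m$ pieces, has service cost at most $2\cdot\OPT_h$ and movement cost at most $C\cdot\OPT_h$.
\end{thm}

In Section~\ref{sec:frac} we maintain a probability measure that puts mass $\frac1{2h}$ on points where the current request is cheap. In Section~\ref{sec:round} we turn this measure into $k$ servers. All measures in this section and the next are compactly supported Borel measures.

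\subsection{A fractional solution}\label{sec:frac}

\begin{defn}
For probability measures $\mu,\mu'$ on $\RR^d$, let
\[
\cD(\mu,\mu')=\sup\Big\{\Big|\int\psi\,d\mu-\int\psi\,d\mu'\Big|\ :\ \psi\text{ is convex and $1$-Lipschitz}\Big\}.
\]
\end{defn}

This is a symmetrized form of the barycentric transport cost of~\cite{GRST17}. Dropping the word ``convex'' would give the Wasserstein distance $W_1$.

\begin{prop}\label{prop:frac}
For any sequence of lower semicontinuous requests, one can determine online numbers $\delta_t\ge0$ and probability measures $\mu_t$, with $\mu_0$ the point mass at the origin, such that
\[
\text{(a) }\ \mu_t(\{f_t\le\delta_t\})\ge\frac1{2h},\qquad
\text{(b) }\ \cD(\mu_t,\mu_{t-1})\le2d\,\delta_t,\qquad
\text{(c) }\ \sum_t\delta_t\le2\cdot\OPT_h.
\]
\end{prop}

The requests need not be convex here. Throughout this subsection, $\theta$ is uniform on the ball $B\subset\RR^d$ of radius $1/2$ about the origin. Part (b) rests on the following estimate. Related integrations by parts appear in the analysis of the Steiner point and in the H\"older estimates of~\cite{CCM10}.

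\begin{lemma}\label{lem:tests}
Let $u,v$ be finite convex functions on the open unit ball, and suppose that $u-v$ takes its values in an interval of length $\delta$. Then the laws of $\nabla u(\theta)$ and $\nabla v(\theta)$ are at $\cD$-distance at most $2d\delta$.
\end{lemma}

\begin{proof}
Let $\psi$ be convex and $1$-Lipschitz, and suppose first that $u,v,\psi$ are smooth. Choose a constant $c$ so that $w=u-v+c$ takes values in $[0,\delta]$. The vector field $F=(\nabla\psi)\circ\nabla u$ satisfies $|F|\le1$. Its divergence is the trace of the product of two positive semidefinite Hessians, so $\operatorname{div}F\ge0$. Convexity of $\psi$ gives $\psi(\nabla u)-\psi(\nabla v)\le\ip F{\nabla w}$. With $\mathbf n$ the outer normal of $B$, we get
\[
\int_B\big(\psi(\nabla u)-\psi(\nabla v)\big)\le\int_{\partial B}w\ip F{\mathbf n}-\int_Bw\operatorname{div}F\le\delta\,|\partial B|=2d\delta\,|B|.
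\]
Exchanging $u$ and $v$ gives the opposite inequality.

In general, mollify $u$, $v$ and $\psi$. This preserves the hypotheses on a neighborhood of $B$. The mollified gradients converge boundedly and almost everywhere on $B$, and the mollified $\psi$ converges uniformly.
\end{proof}

The lemma is false for $W_1$. For $d=1$, the function $\theta^2$ and its piecewise linear interpolation with mesh $\sqrt\delta$ differ by $O(\delta)$, while the laws of their derivatives are at $W_1$-distance $\Omega(\sqrt\delta)$.

To prove the proposition we use the work function of a \emph{single} server, with each request capped at a level $\delta_t$. The cap serves two purposes. It bounds the change of the work function uniformly, as Lemma~\ref{lem:tests} requires. It also limits what an offline server is charged for a request that another offline server handles.

\begin{proof}[Proof of Proposition~\ref{prop:frac}]
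Let $\eps=\frac1{2h}$. With $\delta_t$ to be chosen below, put $W_0(x)=|x|$ and
\[
W_t(x)=\min_y\big\{W_{t-1}(y)+\min\{f_t(y),\delta_t\}+|x-y|\big\}.
\]
Each $W_t$ is $1$-Lipschitz and satisfies $W_t(x)\ge|x|$. On the open unit ball define
\[
u_t(\theta)=\max_x\big\{\ip\theta x-W_t(x)\big\},\qquad
v_t(\theta)=\max_x\big\{\ip\theta x-W_{t-1}(x)-f_t(x)\big\}.
\]
The maxima are attained, these functions are finite and convex, and $u_0=0$. The gap $G_t=u_{t-1}-v_t$ is nonnegative and does not depend on $\delta_t$. Since $\max_x\{\ip\theta x-|x-y|\}=\ip\theta y$, we have $u_t=\max\{v_t,u_{t-1}-\delta_t\}$, that is,
\begin{equation}\label{eq:drop}
u_{t-1}-u_t=\min\{G_t,\delta_t\}.
\end{equation}
We choose $\delta_t$ to be the lower $\eps$-quantile of $G_t(\theta)$, so that $\Pr[G_t\le\delta_t]\ge\eps$ and $\Pr[G_t<\delta_t]\le\eps$. We let $\mu_t$ be the law of $\nabla u_t(\theta)$. Part (b) follows from \eqref{eq:drop} and Lemma~\ref{lem:tests}.

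For (a), suppose that $G_t(\theta)\le\delta_t$ and that $u_t$ is differentiable at $\theta$. Let $x$ attain the maximum defining $v_t(\theta)$. Then $x$ is a subgradient of $v_t$ at $\theta$. Since $u_t\ge v_t$ with equality at $\theta$, we have $x=\nabla u_t(\theta)$. Moreover,
\[
f_t(x)=\ip\theta x-W_{t-1}(x)-v_t(\theta)\le G_t(\theta)\le\delta_t .
\]

For (c), let $T$ be the number of requests and let $\Delta=\sum_t\delta_t$. By \eqref{eq:drop}, $-\E u_T(\theta)\ge(1-\eps)\Delta$. Since $\E\theta=0$, every path $y_0=0,y_1,\dots,y_T$ satisfies
\[
(1-\eps)\Delta\le-\E u_T(\theta)\le W_T(y_T)\le\sum_t\big(|y_t-y_{t-1}|+\min\{f_t(y_t),\delta_t\}\big).
\]
Sum this over the paths of the $h$ servers of an offline solution. In step $t$, bound the minimum by $f_t$ for the server that serves the request, and by $\delta_t$ for the other $h-1$ servers. This gives $h(1-\eps)\Delta\le\OPT_h+(h-1)\Delta$, which rearranges to $\Delta\le2\cdot\OPT_h$.
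\end{proof}

\subsection{From a measure to $k$ servers}\label{sec:round}

A weak $\eps$-net for $\mu$ is a finite set that meets every closed convex set of $\mu$-measure at least $\eps$. We prove in Section~\ref{sec:nets} that such nets can be chosen stably.

\begin{thm}\label{thm:net}
For all $d\ge1$ and $\eps\in(0,1]$ there are $k,L\le(2^d/\eps)^{O(d^2)}$ and maps $q_1,\dots,q_k$ from probability measures on $\RR^d$ to $\RR^d$ with the following properties.
\begin{enumerate}
\item For every $\mu$, the points $q_1(\mu),\dots,q_k(\mu)$ form a weak $\eps$-net for $\mu$.
\item For all $i$, $\mu$ and $\mu'$, we have $|q_i(\mu)-q_i(\mu')|\le L\cdot\cD(\mu,\mu')$.
\item Every $q_i$ sends the point mass at the origin to the origin.
\end{enumerate}
\end{thm}

The exponent of $1/\eps$ must grow with $d$, even without the second property~\cite{BBZ26}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
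Requests with $m$ pieces are lower semicontinuous, so Proposition~\ref{prop:frac} applies. Take the maps of Theorem~\ref{thm:net} for $\eps=\frac1{2hm}$, and keep server $i$ at $q_i(\mu_t)$. By (a), one of the convex pieces of $\{f_t\le\delta_t\}$ has $\mu_t$-measure at least $\eps$, so it contains a server. Hence the service cost in step $t$ is at most $\delta_t$. By (b), the movement cost in step $t$ is at most $2dkL\,\delta_t$. Now sum over $t$ and use (c).
\end{proof}

\section{Lipschitz weak $\eps$-nets}\label{sec:nets}

We build the net one coordinate at a time. Above each point $y$ of a net for a projection of $\mu$, we look at the height at which a random simplex crosses the vertical line through $y$, and we place new points at averaged quantiles of this height. Slicing arguments of this kind go back to~\cite{ABFK92}.

Stability raises two problems. The crossing height is badly behaved for nearly vertical simplices, and we deal with this by trying many vertical directions. Also, $\cD$ only controls convex test functions, so we must express the crossing height as a difference of convex functions.

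\subsection{Differences of convex functions}

\begin{defn}
For a real function $g$ on a Euclidean space, $\dc g$ is the infimum of $\Lip(g^+)+\Lip(g^-)$ over all representations $g=g^+-g^-$ with $g^+$ and $g^-$ convex.
\end{defn}

This is a seminorm, it is at least $\Lip(g)$, and it does not increase when some variables are fixed. By definition,
\begin{equation}\label{eq:dc}
\Big|\int g\,d\mu-\int g\,d\mu'\Big|\le\dc g\cdot\cD(\mu,\mu').
\end{equation}
The next lemma is a quantitative case of Hartman's composition theorem~\cite{Har59}.

\begin{lemma}\label{lem:compose}
If $\psi:\RR^r\to\RR$ is a supremum of affine functions whose linear coefficients all lie in $[-A,A]$, then $\dc{\psi(g_1,\dots,g_r)}\le3A\sum_i\dc{g_i}$.
\end{lemma}

\begin{proof}
Write $g_i=g_i^+-g_i^-$, and let $\ell=\sum_i(\Lip(g_i^+)+\Lip(g_i^-))$. The function $S=A\sum_i(g_i^++g_i^-)$ is convex and $A\ell$-Lipschitz. The function $\psi(g_1,\dots,g_r)+S$ is a supremum of functions of the form $b+\sum_i\big((A+a_i)g_i^++(A-a_i)g_i^-\big)$ with $|a_i|\le A$. Hence it is convex and $2A\ell$-Lipschitz.
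\end{proof}

For $x\in\RR^n$ write $x=(\bar x,x_n)$ with $\bar x\in\RR^{n-1}$. Call an $n$-tuple $X=(X_1,\dots,X_n)$ of points of $\RR^n$ \emph{$\Lambda$-tame} if every vector $v$ in the linear span of the differences $X_j-X_1$ satisfies $|v_n|\le\Lambda\|\bar v\|_\infty$. Affinely dependent tuples are allowed.

\begin{lemma}\label{lem:cross}
For all $n\ge1$ and $\Lambda\ge1$ there is a family $\Phi$ of at most $(2n^2)^n$ functions $\varphi:(\RR^n)^n\times\RR^{n-1}\to\RR$, each with $\varphi(0,0)=0$ and $\dc\varphi\le2\Lambda\cdot19^n$, such that the following holds. If $X$ is $\Lambda$-tame and $(y,s)\in\conv(X)$, then $\varphi(X,y)=s$ for some $\varphi\in\Phi$.
\end{lemma}

The idea is that Gaussian elimination with complete pivoting only multiplies by ratios of absolute value at most one, and such an operation is a difference of Lipschitz convex functions. The proof is in Appendix~\ref{app:cross}.

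\subsection{Averaged quantiles}

Let $\nu$ be a probability measure on $\RR$ with quantile function $Q_\nu:(0,1)\to\RR$. For an integer $M$ and $1\le i\le M$, define
\[
s_i(\nu)=M\int_{(i-1)/M}^{i/M}Q_\nu(\tau)\,d\tau .
\]

\begin{lemma}\label{lem:quant}
Each $s_i$ is $2M$-Lipschitz with respect to $\cD$. Every interval $J$, open or not, with $\nu(J)\ge2/M$ contains some $s_i(\nu)$.
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$ we have the standard identity
\[
\int_{1-\tau}^1Q_\nu=\inf_{s\in\RR}\Big\{\tau s+\int(x-s)_+\,d\nu(x)\Big\}.
\]
The right side is $1$-Lipschitz with respect to $\cD$, and $s_i$ is $M$ times a difference of two such quantities. For the second claim, $Q_\nu^{-1}(J)$ is an interval of length $\nu(J)$, so it contains some $(\frac{i-1}M,\frac iM)$. Then $s_i(\nu)$ is an average of points of $J$.
\end{proof}

\subsection{Adding one dimension}

For a finite measure $\lambda$ on $\RR^n$, the \emph{$\lambda$-depth} of a point is the infimum of $\lambda(H)$ over the closed halfspaces $H$ that contain it. For $n=0$ we define the depth to be the total mass of $\lambda$. Our induction carries depth instead of mere membership, as in the center nets of~\cite{HJ17}. It uses the following fact, which we prove by the sampling argument of~\cite{GW01}; see also~\cite{HLO23}.

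\begin{lemma}\label{lem:sample}
Let $\mu$ be a probability measure on $\RR^n$, let $R\subseteq\RR^n$ be a Borel set, and let $y\in\RR^{n-1}$. Suppose that $y$ has depth at least $a>0$ with respect to the projection of $\mu|_R$ to $\RR^{n-1}$. If $X_1,\dots,X_n$ are independent samples from $\mu$, then
\[
\Pr\big[y\in\conv\{\bar X_j:X_j\in R\}\big]\ge\tfrac12(a/6)^n.
\]
\end{lemma}

\begin{proof}
Extend the sample to an infinite sequence. Let $\rho_N$ be the distance from $y$ to $\conv\{\bar X_j:j\le N,\ X_j\in R\}$, with $\rho_N=\infty$ if this set is empty.

If $\rho_N>0$, then $\rho_{N+1}<\rho_N$ with conditional probability at least $a$. Indeed, if $\rho_N=\infty$ it suffices that $X_{N+1}\in R$. Otherwise, let $z$ be the point of the hull nearest to $y$. It suffices that $X_{N+1}\in R$ and $\ip{\bar X_{N+1}-y}{z-y}\le0$.

On the other hand, by Carath\'eodory's theorem there are at most $n$ points among $X_1,\dots,X_{N+1}$ whose removal increases the distance. By symmetry, $\Pr[\rho_{N+1}<\rho_N]\le n/(N+1)$. Taking $N=\lfloor2n/a\rfloor$, we conclude that $\Pr[\rho_N=0]\ge1/2$. When $\rho_N=0$, some $n$ of the $N$ points already give distance zero. By a union bound,
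\[
\Pr[\rho_n=0]\ge\tfrac12\binom Nn^{-1}\ge\tfrac12\Big(\frac a{2e}\Big)^n\ge\tfrac12(a/6)^n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
Fix $\eps$. By induction on $n$ we construct $k_n$ maps on probability measures on $\RR^n$ that are $L_n$-Lipschitz, satisfy the third property, and satisfy:
\begin{quote}
$(\ast)$\quad For every measure $\lambda\le\mu$ of total mass at least $\eps$, some $q_i(\mu)$ has $\lambda$-depth at least $\eps3^{-n}$.
\end{quote}
This implies the first property. Take $\lambda=\mu|_K$ for a closed convex set $K$, and note that points outside $K$ have $\lambda$-depth zero. The case $n=0$ is trivial, with $k_0=1$ and $L_0=0$. For $n\ge1$, put
\[
a=\eps3^{-n},\qquad p=\tfrac12(a/6)^n,\qquad\eta=\frac p{4\sqrt n},\qquad\Lambda=\frac{\sqrt n}\eta .
\]
Let $\Phi$ be the family from Lemma~\ref{lem:cross}, let $\Gamma=2\Lambda\cdot19^n$, and let $M=\lceil4|\Phi|/p\rceil$.

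\emph{The directions.} For a unit vector $\omega$, the slab $\{e:|\ip\omega e|<\eta\}$ has uniform measure at most $\eta\sqrt n=p/4$ on the unit sphere. Slabs have VC dimension $O(n)$. For any probability measure and any class of VC dimension $v$, some multiset of $O(v/\beta^2)$ points approximates the measure of every set in the class to within $\beta$~\cite{Tal94}. Hence there is a multiset $\cE$ of $O(n/p^2)$ unit vectors of which each such slab contains at most a $p/2$ fraction.

For each $e\in\cE$, fix an orthonormal basis whose last vector is $e$. Any $n$ points lie in a hyperplane. If its unit normal $\omega$ satisfies $|\ip\omega e|\ge\eta$, then the tuple is $\Lambda$-tame in the basis of $e$, because $\ip\omega v=0$ implies $\eta|v_n|\le|\bar v|\le\sqrt n\|\bar v\|_\infty$. By averaging, for every $\mu$ there is an $e\in\cE$ such that, in the basis of $e$,
\begin{equation}\label{eq:tame}
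\Pr_{X\sim\mu^n}[X\text{ is not $\Lambda$-tame}]\le p/2 .
\end{equation}

\emph{The net.} Take any $e\in\cE$ and work in its basis. Let $\bar\mu$ be the projection of $\mu$ to $\RR^{n-1}$. For $y\in\RR^{n-1}$, let $\nu_{\mu,y}$ be the law of $\varphi(X,y)$, where $X\sim\mu^n$ and $\varphi$ is independent and uniform in $\Phi$. For each map $q$ of the $(n-1)$-dimensional construction and each $i\le M$, we include the map
\[
\mu\ \longmapsto\ \big(y,\ s_i(\nu_{\mu,y})\big),\qquad\text{where }y=q(\bar\mu).
\]
Doing this for all $e\in\cE$ gives $k_n=|\cE|Mk_{n-1}$ maps. The third property holds because $\varphi(0,0)=0$.

\emph{Stability.} If $\chi:\RR\to\RR$ is convex and $1$-Lipschitz, then $\dc{\chi\circ\varphi}\le3\Gamma$ by Lemma~\ref{lem:compose}. Change the laws of $X_1,\dots,X_n$ from $\mu$ to $\mu'$ one at a time, using \eqref{eq:dc}, and then change $y$ to $y'$. This gives
\[
\cD(\nu_{\mu,y},\nu_{\mu',y'})\le3\Gamma\big(n\,\cD(\mu,\mu')+|y-y'|\big).
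\]
Projection does not increase $\cD$. By Lemma~\ref{lem:quant} we may therefore take $L_n=L_{n-1}+6M\Gamma(n+L_{n-1})$. Each of $|\cE|$, $M$ and $\Gamma$ is at most $(2^n/\eps)^{O(n)}$, so $k_d,L_d\le(2^d/\eps)^{O(d^2)}$.

\emph{Depth.} Given $\lambda\le\mu$ as in $(\ast)$, choose $e$ satisfying \eqref{eq:tame}. By induction, some $y=q(\bar\mu)$ has depth at least $3a$ with respect to the projection of $\lambda$. Write $s_i=s_i(\nu_{\mu,y})$. Suppose for contradiction that each $(y,s_i)$ lies in a closed halfspace $H_i$ with $\lambda(H_i)<a$.

The boundary of $H_i$ is not parallel to $e$, since then we would have $\lambda(H_i)\ge3a$. So $H_i$ contains either the upward or the downward vertical ray from $(y,s_i)$. Let $s^+$ be the least $s_i$ of the upward kind, and let $H^+$ be its halfspace. If there is none, put $s^+=+\infty$ and $H^+=\emptyset$. Define $s^-$ and $H^-$ in the same way from the greatest $s_i$ of the downward kind. Then no $s_i$ lies in $J=\{s:s^-<s<s^+\}$.

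The set $R=\RR^n\setminus(H^+\cup H^-)$ is convex, and $(y,s)\in R$ implies $s\in J$. Passing to $R$ removes $\lambda$-mass at most $2a$, and $\mu\ge\lambda$. So $y$ has depth at least $a$ with respect to the projection of $\mu|_R$. By Lemma~\ref{lem:sample} and \eqref{eq:tame}, with probability at least $p/2$ the tuple $X\sim\mu^n$ is $\Lambda$-tame and $\conv(X)\cap R$ contains a point $(y,s)$. In that case some $\varphi\in\Phi$ has $\varphi(X,y)=s\in J$. Therefore
\[
\nu_{\mu,y}(J)\ge\frac p{2|\Phi|}\ge\frac2M .
\]
By Lemma~\ref{lem:quant}, $J$ contains some $s_i$, a contradiction.
\end{proof}

\section{Lower bounds}

We now show that neither the number of servers nor the ratio in Theorem~\ref{thm:main} can be made polynomial in $h$ and $d$ together. All requests in this section are compact convex sets.

\subsection{Many servers are necessary}

\begin{thm}\label{thm:servers}
For $h\ge2$ we have $\kappa(h,d)>d/2$. For $h\ge70$ and $d\ge4h^2$ we have
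\[
\kappa(h,d)>\big\lfloor\sqrt d/h\big\rfloor^{h/4}.
\]
\end{thm}

Since $\kappa$ is nondecreasing in $h$, this implies the bounds stated in the introduction.

We place a continuum of offline solutions near a rapidly stretched curve. On such a curve, whether a point lies in a convex hull is governed by a system of intervals. This is the stair-convexity of Bukh, Matou\v{s}ek and Nivasch~\cite{BMN11}, and the interval problem is related to the interval chains of~\cite{AKNSS08}. An online algorithm could defeat a fixed family of offline solutions by copying one of them. We therefore let the offline servers step away from the online ones, at a negligible average cost.

\begin{defn}
The triple $(k,h,d)$ is \emph{avoidable} if the following holds. Given any $k$ partitions of $[0,h)$, each into $d+1$ possibly empty intervals, one can select an interval from each partition so that, for every $y\in[0,1)$, at least one of $y,y+1,\dots,y+h-1$ lies in no selected interval.
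\end{defn}

\begin{lemma}\label{lem:reduce}
If $(k,h,d)$ is avoidable, then no deterministic algorithm with $k$ servers chases convex bodies in $\RR^d$ competitively against $h$ servers.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$. Put $R_0=1$, and for $i=1,\dots,d$ put
\[
M_i=16dR_{i-1},\qquad A_i=(4M_i)^k,\qquad\beta_i=\frac{4A_iM_i\ln(4A_iM_i)}\eta,\qquad R_i=A_ie^{\beta_ih}.
\]

\emph{The offline solutions.} For each online server $q$ and each coordinate $i$, we keep an \emph{anchor} $a_{q,i}\ge1$, initially $1$. After each step, if $\max\{q_i,1\}\notin(a_{q,i}/2,2a_{q,i})$, we reset the anchor to $\max\{q_i,1\}$. The \emph{zone} of the anchor is the open interval $(a_{q,i}/4,\,M_ia_{q,i})$.

For $z\in[0,h)$, let $X_i(z)$ be the least number that is at least $e^{\beta_iz}$ and lies in none of the $k$ zones of coordinate $i$. The endpoints of each zone have ratio $4M_i$, so
\[
1\le e^{\beta_iz}\le X_i(z)\le A_ie^{\beta_iz}\le R_i .
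\]
Also $X_i$ is nondecreasing. Let $X(z)=(X_1(z),\dots,X_d(z))$. For each $y\in[0,1)$, offline solution $y$ keeps its servers at $X(y),X(y+1),\dots,X(y+h-1)$.

Suppose that an anchor in coordinate $i$ is reset from $a$ to $a'$. Then $|a-a'|\ge\max\{a,a'\}/2$, and the online server has moved at least $|a-a'|$ in coordinate $i$ since the previous reset. The value $X_i(z)$ can change only if the old or the new zone meets $[e^{\beta_iz},A_ie^{\beta_iz}]$. These $z$ form a set of measure at most $2\ln(4A_iM_i)/\beta_i$, and for each of them the change is at most $A_iM_i\max\{a,a'\}$. So the reset costs the offline solutions at most $\eta|a-a'|$ on average over $y$. Including the initial move, their average total cost is at most
\begin{equation}\label{eq:avg}
h\sqrt d\,R_d+\eta\sqrt d\cdot\ALG .
\end{equation}

\emph{The requests.} Fix an online server $q$ and write $a_i=a_{q,i}$. Let $T_i=\{z:X_i(z)\ge M_ia_i\}$. This is a final segment of $[0,h)$, and outside it we have $X_i(z)\le a_i/4$. The sets
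\[
S_i=T_i\setminus\bigcup_{l>i}T_l\quad(1\le i\le d),\qquad S_0=[0,h)\setminus\bigcup_lT_l
\]
partition $[0,h)$ into $d+1$ intervals. We claim that for each $i$, the point $q$ is at distance at least $1/16$ from $\conv\{X(z):z\notin S_i\}$.

Suppose first that $i\ge1$ and $q_i<1$. Then $a_i<2$, so $X_i(z)\le a_i/4$ is impossible. Hence $X_i(z)\ge M_i\ge16$ for all $z$, and the claim holds. If $i\ge1$ and $q_i\ge1$, consider the linear function
\[
g(x)=x_i-\sum_{l>i}\frac{x_l}{16d\,a_l},
\]
whose gradient has norm at most $2$. Since $q_i>a_i/2$ and $q_l<2a_l$, we have $g(q)\ge a_i/2-1/8$. Let $z\notin S_i$. Either $z\notin T_i$, and then $g(X(z))\le a_i/4$, or $z\in T_l$ for some $l>i$, and then $g(X(z))\le R_i-M_l/(16d)\le0$. In both cases $g(q)-g(X(z))\ge1/8$. For $i=0$, use the same function without the term $x_i$. Then $g(q)\ge-1/8$, while $g(X(z))\le-1$ for $z\notin S_0$. This proves the claim.

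Apply avoidability to the partitions of the $k$ online servers, and let $U$ be the set of $z$ in no selected interval. The next request is the closed convex hull of $X(U)$. Every offline solution has a server in this set. By the claim, the algorithm pays at least $1/16$. Thus $\ALG\to\infty$ as the process is repeated, while $\OPT_h$ is at most \eqref{eq:avg}. The competitive ratio is therefore at least $1/(\eta\sqrt d)$, and $\eta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:servers}]
We verify avoidability. If a partition has an empty interval, we select it and disregard that partition. In every other partition, at least $d+2-h$ intervals lie inside a single set $[j,j+1)$ with $j\in\{0,\dots,h-1\}$. We reduce such an interval modulo $1$ and call it an \emph{option} of \emph{color} $j$. Options of the same color from the same partition are disjoint. We must select one option from each partition so that no point of $[0,1)$ is covered by all $h$ colors. The at most $kd$ cuts of the partitions, taken modulo $1$, divide $[0,1)$ into $N\le kd+1$ intervals, which we call \emph{atoms}. Each option is a nonempty run of consecutive atoms.

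Let $h=2$ and $k\le d/2$. Each partition has at least $k$ options of one color, and we keep only these. Among all kept options, select one that ends first. It meets at most one kept option of each other partition. Discard those options and the partition just handled, and repeat. The selected options are pairwise disjoint. By Lemma~\ref{lem:reduce}, $\kappa(2,d)>d/2$, and the first bound follows by monotonicity in $h$.

Now let $h\ge70$, $b=\lfloor\sqrt d/h\rfloor\ge2$, and $k\le b^{h/4}$. Put $S=\lfloor(h-1)/2\rfloor$. Since $d\le\frac94b^2h^2$ and $2^{h/4-3}>3h^2$, we have
\[
N\le3h^2b^{h/4+2}<b^{h/2-1}\le b^S .
\]
Number the atoms consecutively. For $s=1,\dots,S$, a \emph{window} of level $s$ is a run of $2b^s$ indices starting at a multiple of $b^s$. Assign each option whose length lies in $[b^{s-1},b^s)$ to a window of level $s$ that contains it. Give every window an independent uniformly random color, and \emph{approve} an option if its color agrees with that of its window.

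Each partition has at least $d/2$ options, and at most $2b$ of them share both a window and a color. So its options give at least $d/(4b)$ distinct pairs of a window and a color. The probability that none of them is approved is at most
\[
\exp\Big(-\frac d{4bh}\Big)\le e^{-bh/4}<\frac1k .
\]
Hence for some coloring every partition has an approved option, which we select. An atom lies in at most $2S<h$ windows, so the selected options cover it with fewer than $h$ colors. Lemma~\ref{lem:reduce} completes the proof.
\end{proof}

The offline solutions in Lemma~\ref{lem:reduce} act online. Choosing $y$ at random therefore gives the same lower bounds for randomized algorithms against an adaptive online adversary.

\subsection{The ratio is large for any number of servers}

The next result adapts Matou\v{s}ek's lower bound for weak $\eps$-nets in high dimension~\cite{Mat02}.

\begin{thm}\label{thm:ratio}
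For every $k$, every deterministic algorithm that chases convex bodies in $\RR^d$ with $k$ servers has competitive ratio $2^{\Omega(\min\{h,\sqrt d\})}$ against $h$ servers.
\end{thm}

\begin{proof}
Let $r=\min\{h,\lfloor\sqrt d\rfloor\}$, which we may assume to be large, and let $T=\lfloor e^{r/8}/100\rfloor$. All requests lie in a fixed subspace of dimension $r^2$, equipped with the standard Gaussian measure.

For any set $P$ of at most $T$ points in this subspace, we construct a convex body of measure at least $0.13$ at distance at least $1/2$ from $P$. For each $x\in P$ with $|x|\ge\sqrt r$, take the halfspace $\{z:\ip z{x/|x|}\le\sqrt r/2\}$. Its complement has measure at most $e^{-r/8}$. For each other $x\in P$, a uniformly random unit vector $v$ satisfies $\ip vx\ge1/2$ with probability at most $e^{-r/8}$. So some $v$ has $\ip vx<1/2$ for all of these points, and we take the halfspace $\{z:\ip zv\ge1\}$, whose measure exceeds $0.15$. Intersect all these halfspaces with the ball of radius $10r$ about the origin, whose complement has measure at most $0.01$. The result is the required body.

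Make $T$ such requests, where $P$ consists of the origin and the points at which the algorithm served the earlier requests. The server that serves a request has traveled at least $1/2$ since it last served one, or since the start. Hence $\ALG\ge T/2$.

On the other hand, $r$ independent Gaussian points meet all $T$ bodies with probability at least $1-T\cdot0.87^r\ge0.99$. Their norms sum to at most $2r^2$ with probability at least $1/2$. So $\OPT_h\le2r^2$. Running the construction at a large scale makes any additive constant negligible, and the ratio is at least $T/(4r^2)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABFK92} N.~Alon, I.~B\'ar\'any, Z.~F\"uredi, and D.~Kleitman. Point selections and weak $\eps$-nets for convex hulls. \emph{Combin. Probab. Comput.} 1, 1992.

\bibitem{AKNSS08} N.~Alon, H.~Kaplan, G.~Nivasch, M.~Sharir, and S.~Smorodinsky. Weak $\eps$-nets and interval chains. \emph{J. ACM} 55, 2008.

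\bibitem{AK92} N.~Alon and D.~Kleitman. Piercing convex sets and the Hadwiger--Debrunner $(p,q)$-problem. \emph{Adv. Math.} 96, 1992.

\bibitem{AGGT21} C.~J. Argue, A.~Gupta, Z.~Tang, and G.~Guruganesh. Chasing convex bodies with linear competitive ratio. \emph{J. ACM} 68, 2021.

\bibitem{BBZ26} S.~Bhore, R.~Browne, and D.~W. Zheng. Strong lower bounds for weak epsilon-nets. arXiv:2610.40982, 2026.

\bibitem{BCR23} S.~Bubeck, C.~Coester, and Y.~Rabani. The randomized $k$-server conjecture is false! \emph{STOC}, 2023.

\bibitem{BKLLS20} S.~Bubeck, B.~Klartag, Y.~T. Lee, Y.~Li, and M.~Sellke. Chasing nested convex bodies nearly optimally. \emph{SODA}, 2020.

\bibitem{BLLS19} S.~Bubeck, Y.~T. Lee, Y.~Li, and M.~Sellke. Competitively chasing convex bodies. \emph{STOC}, 2019.

\bibitem{BRS21} S.~Bubeck, Y.~Rabani, and M.~Sellke. Online multiserver convex chasing and optimization. \emph{SODA}, 2021. arXiv:2004.07346.

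\bibitem{BMN11} B.~Bukh, J.~Matou\v{s}ek, and G.~Nivasch. Lower bounds for weak epsilon-nets and stair-convexity. \emph{Israel J. Math.} 182, 2011.

\bibitem{CCM10} F.~Chazal, D.~Cohen-Steiner, and Q.~M\'erigot. Boundary measures for geometric inference. \emph{Found. Comput. Math.} 10, 2010.

\bibitem{Chr26} N.~Christianson. A linear lower bound for convex body chasing in every norm. arXiv:2610.32670, 2026.

\bibitem{CHM26} C.~Coester, Y.~Huang, and M.~Mitzenmacher. Competitive online clustering with movement cost. arXiv:2610.22824, 2026.

\bibitem{CKZ26} C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.

\bibitem{FL93} J.~Friedman and N.~Linial. On convex body chasing. \emph{Discrete Comput. Geom.} 9, 1993.

\bibitem{GW01} B.~G\"artner and E.~Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.} 25, 2001.

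\bibitem{GRST17} N.~Gozlan, C.~Roberto, P.-M. Samson, and P.~Tetali. Kantorovich duality for general transport costs and applications. \emph{J. Funct. Anal.} 273, 2017.

\bibitem{HJ17} S.~Har-Peled and M.~Jones. Journey to the center of the point set. arXiv:1712.02949.

\bibitem{Har59} P.~Hartman. On functions representable as a difference of convex functions. \emph{Pacific J. Math.} 9, 1959.

\bibitem{HLO23} S.~Hayakawa, T.~Lyons, and H.~Oberhauser. Estimating the probability that a given vector is in the convex hull of a random sample. \emph{Probab. Theory Related Fields} 185, 2023.

\bibitem{MMS90} M.~Manasse, L.~McGeoch, and D.~Sleator. Competitive algorithms for server problems. \emph{J. Algorithms} 11, 1990.

\bibitem{Mat02} J.~Matou\v{s}ek. A lower bound for weak $\eps$-nets in high dimension. \emph{Discrete Comput. Geom.} 28, 2002.

\bibitem{OAI26} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, 2026.

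\bibitem{RS15} A.~Rok and S.~Smorodinsky. A short proof of the first selection lemma and weak $\frac1r$-nets for moving points. arXiv:1512.07505.

\bibitem{Sel20} M.~Sellke. Chasing convex bodies optimally. \emph{SODA}, 2020.

\bibitem{ST85} D.~Sleator and R.~Tarjan. Amortized efficiency of list update and paging rules. \emph{Commun. ACM} 28, 1985.

\bibitem{Tal94} M.~Talagrand. Sharper bounds for Gaussian and empirical processes. \emph{Ann. Probab.} 22, 1994.

\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:cross}}\label{app:cross}

Dividing all last coordinates by $\Lambda$, and multiplying the output by $\Lambda$, reduces the lemma to the case $\Lambda=1$. Define
\[
H(a,u)=\max_{|\tau|\le2}\{2\tau u-\tau^2a\},\qquad\gamma(a,b,c)=\frac{H(a,b+c)-H(a,b-c)}4 .
\]
If $a>0$ and $|u|\le2a$, then $H(a,u)=u^2/a$. Hence $\gamma(a,b,c)=bc/a$ whenever $a>0$ and $|b|,|c|\le a$. Also $\gamma(0,0,0)=0$. Each of $H(a,b\pm c)$ is a maximum of linear functions of $(a,b,c)$ with coefficients in $[-4,4]$. By Lemma~\ref{lem:compose},
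\begin{equation}\label{eq:gate}
\dc{\gamma(g_1,g_2,g_3)}\le18\max_i\dc{g_i}.
\end{equation}

Given any $(X,y)$, form the $n\times n$ matrix with rows $r_1=(y,0)-X_1$ and $r_j=X_j-X_1$ for $2\le j\le n$. A \emph{pivot} is a triple $(j,l,\sigma)$ with $2\le j\le n$, $1\le l\le n-1$ and $\sigma\in\{\pm1\}$. Applying it means updating all entries simultaneously by
\[
r_{i,l'}\ \leftarrow\ r_{i,l'}-\sigma\,\gamma(\sigma r_{j,l},\ r_{i,l},\ r_{j,l'}).
\]
For each sequence of $n-1$ pivots, let $\varphi(X,y)$ be the final value of $-r_{1,n}$. This defines a family of at most $(2n^2)^n$ functions on the whole space, each vanishing at zero. The initial entries are linear functions of $(X,y)$ with seminorm at most $2$. By \eqref{eq:gate}, each pivot multiplies the largest seminorm of an entry by at most $19$. So $\dc\varphi\le2\cdot19^n$.

Now suppose that $X$ is $1$-tame and $(y,s)\in\conv(X)$. Let $V$ be the span of the differences $X_j-X_1$. There are coefficients $c_j\ge0$ with $\sum_{j\ge2}c_j\le1$ such that initially
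\begin{equation}\label{eq:inv}
r_2,\dots,r_n\in V\qquad\text{and}\qquad r_1+(0,s)=\sum_{j\ge2}c_jr_j .
\end{equation}
At each stage, choose $j\ge2$ and $l\le n-1$ to maximize $|r_{j,l}|$. Call the maximum $A$, and choose $\sigma$ so that $\sigma r_{j,l}=A$. We show that \eqref{eq:inv} is preserved.

By the choice of pivot and by \eqref{eq:inv}, we have $|r_{i,l}|\le A$ for all $i$, including $i=1$. By the choice of pivot and by tameness, we have $|r_{j,l'}|\le A$ for all $l'$, including $l'=n$. If $A=0$, then $r_2,\dots,r_n$ are all zero and the update changes nothing. If $A>0$, the update applies the linear map
\[
z\ \mapsto\ z-\frac{z_l}{r_{j,l}}\,r_j
\]
to every row. This map preserves $V$ and fixes $(0,s)$, so it preserves \eqref{eq:inv}. It also sends the nonzero row $r_j$ to zero and keeps zero rows at zero.

After $n-1$ stages we therefore have $r_2=\dots=r_n=0$. Then \eqref{eq:inv} gives $r_1=-(0,s)$, so the function $\varphi$ of this pivot sequence satisfies $\varphi(X,y)=s$. \qed

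\end{document}
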